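\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rt}{\widetilde{\R}}
\newcommand{\Rh}{\widehat{\R}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\hcl}[1]{\langle #1\rangle^{\wedge}}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Nothing lies between powers and the exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Rt$ be an o-minimal expansion of the real field defining the restricted exponential function. We prove that every structure between $\Rt$ and $(\Rt,\exp)$ either defines $\exp$ or is generated over $\Rt$ by power functions. In particular, $\R_{\an}^{\R}$ is a maximal polynomially bounded reduct of $\R_{\an,\exp}$, as van den Dries and Miller conjectured in 1996. We also prove that $\R_{\an}^{\Lambda}$ is the largest reduct of $\R_{\an}^{\R}$ with field of exponents $\Lambda$, which answers a question of Jones and Le Gal for these structures.
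\end{abstract}

\maketitle

\section{Introduction}

This paper is about the structures that lie between an o-minimal expansion of the real field and its expansion by the exponential function. Background on o-minimality can be found in \cite{tame}. All structures on $\R$ are assumed to expand the real field, \emph{definable} allows parameters, and \emph{reduct} and \emph{expansion} refer to inclusion of the collections of definable sets. We identify structures having the same definable sets, and we include o-minimality in the term \emph{polynomially bounded}.

Let $\Rt$ be o-minimal. Its field of exponents $k(\Rt)$ consists of those $r\in\R$ for which $x\mapsto x^r$ is definable on $(0,+\infty)$. We denote by $\Rt^{\Lambda}$ its expansion by the powers with exponents in $\Lambda\subseteq\R$, and by $\Rt_{\exp}$ its expansion by $\exp$. The \emph{restricted} exponential and powers are $\exp|_{[0,1]}$ and the functions $x^r|_{[1,2]}$, $r\in\R$. Miller \cite{hard} proved that $\Rt$ is either polynomially bounded or defines $\exp$. He also proved \cite{power} that $\R_{\an}^{\R}$ is polynomially bounded, where $\R_{\an}$ is the real field with restricted analytic functions. Van den Dries and Miller \cite[2.5(6)]{geocat} conjectured that no structure lies strictly between $\R_{\an}^{\R}$ and $\R_{\an,\exp}$.

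Jones and Le Gal \cite[Theorem 1.1]{JL} established an analogue for powers: if $\Rt$ defines the restricted powers, then it is the only structure between $\Rt$ and $\Rt^{\R}$ with field of exponents $k(\Rt)$. Our main result raises the upper bound from $\Rt^{\R}$ to $\Rt_{\exp}$.

\begin{thm}\label{main}
Let $\Rt$ be an o-minimal structure that defines the restricted exponential function, and let $\Rh$ lie between $\Rt$ and $\Rt_{\exp}$. Then either $\Rh=\Rt_{\exp}$, or $\Rh=\Rt^{\Lambda}$ where $\Lambda=k(\Rh)$.
\end{thm}

\begin{cor}
The conjecture of van den Dries and Miller is true. More precisely, the proper reducts of $\R_{\an,\exp}$ that expand $\R_{\an}$ are exactly the structures $\R_{\an}^{\Lambda}$, with $\Lambda$ a subfield of $\R$.
\end{cor}

Thus the exponential can be removed from the definition of a set, unless that set gives the exponential back.

\begin{ex}
On the strip $|x-y|\le 1$, the formula $f(x,y)=\log(e^x+e^y)$ applies $\exp$ and $\log$ to unbounded arguments. Yet $f$ is definable in $\R_{\an}$, because $f(x,y)=x+\log(1+e^{y-x})$. By the theorem, such a rewriting exists for any $f$ definable in $\R_{\an,\exp}$, in any number of variables, as soon as $(\R_{\an},f)$ defines no irrational power.
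\end{ex}

The earlier results on the conjecture concern functions of one variable. Soufflet \cite[Proposition 5.1]{Sou} and Kuhlmann and Kuhlmann \cite[Corollary 2]{KK} showed that a polynomially bounded structure between $\R_{\an}^{\R}$ and $\R_{\an,\exp}$ defines no new subset of $\R^2$. Combining \cite{KK} with their theorem, Jones and Le Gal obtained Theorem \ref{main} for subsets of $\R^2$ \cite[Proposition 1.3]{JL}. Over the reals, however, the definable subsets of the plane do not determine an o-minimal structure. Over a saturated field they do, but there \cite{KK} describes only germs, and Randriambololona \cite{Ran} showed that germs need not determine unary functions over a non-archimedean field.

Applying Theorem \ref{main} to $(\Rt,X)$ gives the next statement. For graphs of unary functions, its last assertion is \cite[Corollary 1.4]{JL}.

\begin{cor}
Let $\Rt$ be as in Theorem \ref{main}. If $X\subseteq\R^n$ is definable both in $\Rt_{\exp}$ and in some polynomially bounded expansion of $\Rt$ with field of exponents $\Lambda$, then $X$ is definable in $\Rt^{\Lambda}$. In particular, the sets definable in both $\R_{\an}$ and $\R_{\exp}$ are exactly those definable in $(\R,+,\cdot,\exp|_{[0,1]})$.
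\end{cor}

In Theorem \ref{main}, restricted powers would not suffice in place of the restricted exponential. Indeed, by Bianconi \cite{Bia}, finitely many powers never define all restricted powers over the real field. So adding $\exp|_{[0,1]}$ to the real field with all powers gives a proper expansion, and this expansion is a reduct of $\R_{\an}^{\R}$. Nor can we omit the hypothesis that $\Rh$ expands $\Rt$, since $\R_{\an,\exp}$ has infinitely many maximal polynomially bounded reducts \cite{Ran}.

Jones and Le Gal ask whether, by contrast, $\Rt$ is the unique maximal reduct of $\Rt^{\R}$ with field of exponents $k(\Rt)$. Our methods give a positive answer in the classical cases. Say that a structure \emph{has power expansions} if, for every definable $f:\R\to\R$ and every $N\in\N$, there is a finite sum $s(x)=\sum c_ix^{r_i}$, with $c_i,r_i\in\R$, such that $f(x)-s(x)=o(x^{-N})$ at $+\infty$. All reducts of $\R_{\an}^{\R}$ have this property, by \cite[Proposition 4.5]{power}.

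\begin{thm}\label{largest}
Let $\Rt$ be a polynomially bounded structure that defines the restricted powers, and suppose that $\Rt^{\R}$ has power expansions. Then every reduct of $\Rt^{\R}$ with field of exponents $k(\Rt)$ is a reduct of $\Rt$.
\end{thm}

This applies to each $\R_{\an}^{\Lambda}$. For instance, a set $X$ definable in $\R_{\an}^{\R}$ is globally subanalytic if and only if $(\R,+,\cdot,X)$ defines no irrational power. We do not settle the question for structures without power expansions.

Section \ref{setting} reduces Theorem \ref{main} to a statement about the definable closure of one element $x$ over a model $M$, and derives that statement from the later lemmas. The reduction is due to van den Dries; its relevance to the conjecture is noted in \cite{Ran}, and it is also the first step in \cite{JL}. After that, we count ranks instead of rewriting terms. Section \ref{valuation} introduces \emph{monomial} extensions, in which ranks can be read from value groups. Section \ref{exps} shows that closing under $\exp$ gives such an extension, provided that one starts from a field closed under $\log$. These tools are classical: they come from \cite{DMM,Tconv,DS}, and \cite{KK} describes exponential Hardy fields in the same way.

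The difficulty, isolated in Section \ref{logs}, is that an iterated logarithm $y$ of $x$ may be immediate over $M$, and then no monomial extension of $M$ contains it. The new step, in Section \ref{avoid}, is to count ranks over the model generated by $M$ and $y$, and then to discard $y$ by the exchange property. Section \ref{powers} proves Theorem \ref{largest}. Along the way it recovers the theorem of Jones and Le Gal, which we do not use.

\section{The reduction to one element and the proof}\label{setting}

Our languages contain a constant for each real number. Let $\mathcal S$ be an o-minimal structure on $\R$, let $\Rh$ be a reduct of $\mathcal S$, and let $\Rt$ be a reduct of $\Rh$. An elementary extension $\mathcal U$ of $\mathcal S$, with underlying field $U$, has corresponding reducts $\widehat{\mathcal U}\succeq\Rh$ and $\widetilde{\mathcal U}\succeq\Rt$. We use the same symbol for a definable set or function and for its interpretation in $\mathcal U$. For $K,A\subseteq U$, we write $K\cl{A}$ for the definable closure of $K\cup A$ in $\widetilde{\mathcal U}$, and $K\hcl{A}$ for its definable closure in $\widehat{\mathcal U}$. By o-minimality, both operators have the exchange property.

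The following is a form of \cite[Lemma 4.7]{pairs}.

\begin{lemma}\label{reduction}
Suppose that $M\hcl{x}=M\cl{x}$ whenever $\mathcal S\preceq\mathcal M\preceq\mathcal U$ and $x\in U$. Then $\Rh=\Rt$.
\end{lemma}

\begin{proof}
We show, by induction on the number of variables, that functions definable in $\Rh$ are definable in $\Rt$. Constants are, so let $f:\R^n\times\R\to\R$ be definable in $\Rh$, with $n\ge0$.

Fix $\mathcal M\succeq\mathcal S$ and $a\in M^n$. By hypothesis and compactness, there are finitely many unary functions $g_i$, definable in $\widetilde{\mathcal M}$, such that the sets $\{x:f(a,x)=g_i(x)\}$ cover $M$. These sets are finite unions of points and intervals, so $f(a,\cdot)$ is definable in $\widetilde{\mathcal M}$. That is, $f(a,\cdot)=g(b,\cdot)$ for some $g$ definable in $\Rt$ and some tuple $b$ from $M$.

As $\mathcal M$ and $a$ were arbitrary, compactness shows that finitely many functions $g$ suffice. Using an extra parameter, we combine them into one function $g:\R^m\times\R\to\R$. Definable choice in $\Rh$ gives $\beta:\R^n\to\R^m$ with $f(a,x)=g(\beta(a),x)$ for all $a$ and $x$. By induction $\beta$ is definable in $\Rt$, and hence so is $f$.
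\end{proof}

We rely on the following theorem. In it, $\log$ is extended by $0$ to nonpositive arguments.

\begin{thm}[van den Dries and Speissegger {\cite[Theorem B]{DS}}]\label{QE}
Let $\Rt$ be polynomially bounded and define the restricted exponential, and give it a function symbol for each definable function. Then $\Rt_{\exp}$ is o-minimal, and the theory of $(\Rt,\exp,\log)$ eliminates quantifiers and is universally axiomatizable.
\end{thm}

Now let $\Rt$ and $\Rh$ be as in Theorem \ref{main}, and assume that $\Rh$ does not define $\exp$. By Miller's dichotomy, $\Rt$ is polynomially bounded. So $\Rh$ is o-minimal by Theorem \ref{QE}, and it too is polynomially bounded. Put $\Lambda=k(\Rh)$. The structure $\Rt^{\Lambda}$ is a reduct of $\Rh$, has field of exponents $\Lambda$, and has the same expansion by $\exp$ as $\Rt$. Replacing $\Rt$ by $\Rt^{\Lambda}$, we may assume that
\begin{equation}\label{standing}
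\Rt\text{ and }\Rh\text{ are polynomially bounded, and }k(\Rt)=k(\Rh)=\Lambda.
\end{equation}
By Lemma \ref{reduction}, Theorem \ref{main} then follows from the next statement.

\begin{claim}
If $\Rt_{\exp}\preceq\mathcal M\preceq\mathcal U$ and $x\in U$, then $M\hcl{x}=M\cl{x}$.
\end{claim}

\begin{proof}
If $x\in M$, both sides equal $M$. Otherwise $x$ satisfies one of the alternatives (A) and (B) of Lemma \ref{alternative}. Lemma \ref{caseA} gives the equality under (A), and Lemma \ref{caseB} gives it under (B).
\end{proof}

\section{The valuation and monomial extensions}\label{valuation}

In this section $\Rt$ is any polynomially bounded structure, $\Lambda=k(\Rt)$, and $\widetilde{\mathcal U}\succeq\Rt$. A subset of $U$ is \emph{closed} if it is definably closed in $\widetilde{\mathcal U}$. Closed sets are elementary substructures and contain $\R$. For closed $K\subseteq L$, the rank $\rk(L|K)\in\N\cup\{\infty\}$ is the size of a basis of $L$ over $K$ for definable closure in $\widetilde{\mathcal U}$. It is additive in towers, and vanishes only if $L=K$.

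Let $v$ be the natural valuation of $U$. Thus $v(a)\ge0$ means that $a$ is \emph{finite}, that is, $|a|<N$ for some $N\in\N$. A \emph{unit} is an element of value $0$. For closed $K$, the group $vK=v(K^{\times})$ is an ordered $\Lambda$-vector space, with $\lambda v(a)=v(|a|^{\lambda})$. Linear algebra in value groups is over $\Lambda$ unless we say otherwise.

\begin{thm}[Preparation Theorem \cite{prep}]
Let $f:\R^n\times\R\to\R$ be definable in $\Rt$. Then $\R^{n+1}$ is a finite union of definable sets, on each of which
\[
f(b,y)=a(b)\,|y-\theta(b)|^{\lambda}\,u(b,y),\qquad |u(b,y)-1|<\tfrac12,
\]
for some $\lambda\in\Lambda$ and some definable functions $a,\theta,u$.
\end{thm}

Call $y\in U$ \emph{immediate} over a subfield $K$ if $y\notin K$ and $v(y-c)\in vK$ for every $c\in K$. This notion involves only the valued field, so it is the same for $\Rt$ and for $\Rh$. The next lemma contains the valuation property \cite{DS} and the Wilkie inequality \cite{Tconv}.

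\begin{lemma}\label{val}
Let $K$ be closed and $y\in U\setminus K$.
\begin{enumerate}
\item If $y$ is immediate over $K$, then $vK\cl{y}=vK$.
\item If $c\in K$ and $v(y-c)\notin vK$, then $vK\cl{y}=vK\oplus\Lambda v(y-c)$. Moreover $v(y-d)\le v(y-c)$ for all $d\in K$.
\item For closed $L\supseteq K$ we have $\dim(vL/vK)\le\rk(L|K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each element of $K\cl{y}$ has the form $f(b,y)$, with $f$ definable in $\Rt$ and $b$ a tuple from $K$. The preparation of $f$ remains valid in $\widetilde{\mathcal U}$. Hence $vK\cl{y}$ is spanned by $vK$ and the values $v(y-d)$ with $d\in K$. This gives (1). In (2), the values $v(y-c)$ and $v(c-d)$ differ, so $v(y-d)$ is their minimum, and both assertions follow. Finally (3) follows from (1) and (2) by adjoining one element at a time.
\end{proof}

We call $L$ a \emph{monomial extension} of the closed set $K$ if $L=K\cl{t_i:i\in I}$ for a family of positive elements whose values are linearly independent over $vK$.

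\begin{lemma}\label{monomial}
Let $L=K\cl{t_i:i\in I}$ be such an extension.
\begin{enumerate}
\item We have $vL=vK\oplus\bigoplus_{i}\Lambda v(t_i)$. Any monomial extension of $L$ is a monomial extension of $K$.
\item If $F$ is closed and $K\subseteq F\subseteq L$, then $\rk(F|K)=\dim(vF/vK)$.
\item No element of $L$ is immediate over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (1) follows from Lemma \ref{val}(2), since each element of $L$ involves only finitely many $t_i$. It shows that the union of two successive generating families still has independent values over $vK$.

For (2), suppose first that $\rk(F|K)$ is finite. Then $F$ lies in an extension $L_0$ of $K$ generated by finitely many of the $t_i$, say $n$ of them. Lemma \ref{val}(3) gives
\[
n=\dim(vL_0/vF)+\dim(vF/vK)\le\rk(L_0|F)+\rk(F|K)\le n.
\]
So both instances of that lemma are equalities. If $\rk(F|K)$ is infinite, we apply the finite case to subextensions of arbitrarily large rank.

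An immediate $y\in L$ would contradict (2) for $F=K\cl{y}$, by Lemma \ref{val}(1).
\end{proof}

\section{Exponentials add only monomials}\label{exps}

In Sections \ref{exps}--\ref{avoid} we work in the setting of the Claim. So $\Rt$ defines the restricted exponential, $\Rh$ lies between $\Rt$ and $\Rt_{\exp}$, assumption \eqref{standing} holds, and $\Rt_{\exp}\preceq\mathcal M\preceq\mathcal U$. The words \emph{closed}, \emph{rank} and \emph{monomial} always refer to $\Rt$. Note that Lemma \ref{val} also holds for $\Rh$, with the same $v$ and the same $\Lambda$.

The structure $\Rt$ defines $\exp$ on each interval $[-N,N]$ and $\log$ on each interval $[1/N,N]$. So a closed set contains the exponentials of its finite elements and the logarithms of its positive units. We call it \emph{log-closed} if it contains the logarithms of all its positive elements. The two lemmas below adapt steps in the proof of quantifier elimination in \cite{DMM}.

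\begin{lemma}\label{logclosed}
Let $K$ be closed. If $vK$ is spanned by values of positive elements $b\in K$ with $\log b\in K$, then $K$ is log-closed.
\end{lemma}

\begin{proof}
A positive $a\in K$ can be written $a=ub_1^{\lambda_1}\cdots b_n^{\lambda_n}$, with $b_i$ as in the statement, $\lambda_i\in\Lambda$, and $u$ a positive unit of $K$. Then $\log a=\log u+\sum\lambda_i\log b_i\in K$.
\end{proof}

\begin{lemma}\label{expclosure}
Every log-closed $K$ has a monomial extension $E$ that is an elementary substructure of $\mathcal U$. In particular, $E$ is definably closed in $\widehat{\mathcal U}$.
\end{lemma}

\begin{proof}
Consider the sets $B$ of positive elements of $U$ such that $(v(b))_{b\in B}$ is linearly independent over $vK$ and $K\cl{B}$ is log-closed. The empty set is one, and both conditions pass to unions of chains. Take a maximal $B$ and put $E=K\cl{B}$.

Let $a\in E$. If $v(e^a)\notin vE$, then $vE\cl{e^a}=vE\oplus\Lambda v(e^a)$, and $E\cl{e^a}$ is log-closed by Lemma \ref{logclosed}. We could then add $e^a$ to $B$, against maximality. So $v(e^a)=v(b)$ for some positive $b\in E$. Then $a-\log b$ is a finite element of $E$, and $e^a=b\exp(a-\log b)\in E$.

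Thus $E$ is a substructure of $(\widetilde{\mathcal U},\exp,\log)$. By Theorem \ref{QE}, it is an elementary one.
\end{proof}

\section{Iterating the logarithm}\label{logs}

To use Lemma \ref{expclosure} we need a log-closed field. We look for one by alternately taking logarithms and subtracting elements of $M$. Such sequences underlie the preparation theorems for logarithmic functions in \cite{LR,prep}. Their inverses are the nested exponentials that Freni \cite{Fre} uses to study immediate types in exponential theories.

\begin{lemma}\label{alternative}
For each $x\in U\setminus M$, at least one of the following holds.
\begin{enumerate}
\item[(A)] Some log-closed monomial extension of $M$ contains $x$.
\item[(B)] There is $y\in U$, immediate over $M$, such that $x$ belongs to every elementary substructure of $\mathcal U$ containing $M$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
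Suppose that (B) fails. We construct $c_n\in M$, signs $\varepsilon_n=\pm1$ and positive $x_n\in U$, for $n\ge0$, such that
\begin{equation}\label{scale}
x=c_0+\varepsilon_0x_0,\qquad \log x_n=c_{n+1}+\varepsilon_{n+1}x_{n+1},\qquad v(x_n)\notin vM.
\end{equation}
At stage $n$, let $y=x$ if $n=0$, and $y=\log x_{n-1}$ otherwise. Then $x$ is obtained from $y$ by exponentials, sign changes and translations by elements of $M$. Hence $y\notin M$, and $y$ is not immediate over $M$ because (B) fails. So we can choose $c_n\in M$ with $v(y-c_n)\notin vM$, and put $x_n=|y-c_n|$.

We next check that
\begin{equation}\label{increasing}
v(x_1)<v(x_2)<\cdots<0.
\end{equation}
If $x_{n+1}$ were finite, \eqref{scale} would give $v(x_n)=v(\exp c_{n+1})\in vM$. So $x_n$ is infinite for $n\ge1$. For these $n$, since $v(c_{n+1})\ne v(x_{n+1})$, we have
\[
v(x_n)<v(\log x_n)=\min\{v(c_{n+1}),v(x_{n+1})\}\le v(x_{n+1}).
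\]
This proves \eqref{increasing}.

Now suppose that $\sum_{i=k}^m\lambda_iv(x_i)=v(b)$, with $\lambda_i\in\Lambda$, $\lambda_k\ne0$, and $b\in M$ positive. Then $\sum_{i=k}^m\lambda_i\log x_i-\log b$ is finite. By \eqref{scale}, the element
\[
s=\sum_{i=k}^m\lambda_i\varepsilon_{i+1}x_{i+1}
\]
therefore differs from some $d\in M$ by a finite element. But $v(s)=v(x_{k+1})<0$ by \eqref{increasing}. Hence $v(x_{k+1})=v(d)\in vM$, a contradiction.

So the values $v(x_n)$, $n\ge0$, are linearly independent over $vM$, and $M\cl{x_0,x_1,\dots}$ is a monomial extension of $M$. By \eqref{scale} it contains $x$ and every $\log x_n$. It is log-closed by Lemmas \ref{monomial}(1) and \ref{logclosed}.
\end{proof}

\section{Avoiding the exponential}\label{avoid}

Fix $x\in U\setminus M$ and put $F=M\hcl{x}$. The set $F$ is closed and contains $M\cl{x}$, which has rank $1$ over $M$. So to prove that $F=M\cl{x}$, it is enough to show that $\rk(F|M)\le1$.

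\begin{lemma}\label{caseA}
If $x$ satisfies \textup{(A)}, then $F=M\cl{x}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{expclosure} to the extension given by (A). The resulting field $E$ contains $F$, and it is a monomial extension of $M$ by Lemma \ref{monomial}(1). Hence $\rk(F|M)=\dim(vF/vM)$ by Lemma \ref{monomial}(2). This dimension is at most $1$, by Lemma \ref{val} for $\Rh$.
\end{proof}

\begin{lemma}\label{caseB}
If $x$ satisfies \textup{(B)}, then $F=M\cl{x}$.
\end{lemma}

\begin{proof}
Let $y$ be given by (B), and put $K=M\cl{y}$. Lemma \ref{val}(1), applied to both $\Rt$ and $\Rh$, gives
\[
vK=vM=v\big(M\hcl{y}\big).
\]
Since $M$ is log-closed, Lemma \ref{logclosed} shows that $K$ is log-closed. Let $E$ be the monomial extension of $K$ given by Lemma \ref{expclosure}. It contains $M\hcl{y}$, which has the same value group as $K$. So Lemma \ref{monomial}(2) yields
\begin{equation}\label{same}
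M\hcl{y}=K.
\end{equation}

By (B) we have $x\in E$, so $E$ contains $G=K\hcl{x}$. By \eqref{same}, $K$ is definably closed in $\widehat{\mathcal U}$, so Lemma \ref{val} for $\Rh$ gives $\dim(vG/vK)\le1$. Using Lemma \ref{monomial}(2) again, we get $\rk(G|K)\le1$, and therefore
\[
\rk(G|M)\le2.
\]

Clearly $F\subseteq G$. If $y\notin F$, the inclusion is proper, and so $\rk(F|M)\le1$. If $y\in F$, then since $y\notin M$, exchange in $\widehat{\mathcal U}$ gives $x\in M\hcl{y}$. In that case $F\subseteq K$ by \eqref{same}, and again $\rk(F|M)\le1$.
\end{proof}

This completes the proof of the Claim, and of Theorem \ref{main}.

\section{Reducts of $\Rt^{\R}$ that need not expand $\Rt$}\label{powers}

We now prove Theorem \ref{largest}. In this section $\Rt$ is polynomially bounded and defines the restricted powers, and $\Lambda=k(\Rt)$. The terminology of Section \ref{valuation} still refers to $\Rt$. For tuples we write $t^{\mu}=\prod_i t_i^{\mu_i}$. We need two theorems of Miller.
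\begin{enumerate}
\item[(M1)] The structure $\Rt^{\R}$ is polynomially bounded. With symbols for the powers and for all functions definable in $\Rt$, its theory eliminates quantifiers and is universally axiomatizable (\cite{power,basics}; see \cite[Theorem 2.1]{JL}).
\item[(M2)] Let $h$ be a function on an open subset of $\R^d$, definable in a polynomially bounded structure. There is $N$ such that $h$ vanishes near each point at which it is \emph{$N$-flat} \cite{flat}. Here $N$-flat means that $h$ is $C^N$ near the point and that all its derivatives of orders $0,\dots,N$ vanish there.
\end{enumerate}
The counterpart of Lemma \ref{expclosure} is the following.

\begin{lemma}\label{powerclosure}
Let $\Rt^{\R}\preceq\mathcal M\preceq\mathcal U$ and let $K\supseteq M$ be closed. Suppose that $vK=vM+\sum_{i=1}^r\Lambda v(t_i)$, where the $t_i\in K$ are positive and their values are $\R$-linearly independent over $vM$. Then the definable closure $E$ of $K$ in $\mathcal U$ is a monomial extension of $K$, and $vE=vM+\sum_i\R v(t_i)$.
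\end{lemma}

\begin{proof}
Extend $\{1\}$ by a set $B$ to a basis of $\R$ over $\Lambda$. Then $E'=K\cl{t_i^{\beta}:i\le r,\ \beta\in B}$ is a monomial extension of $K$ inside $E$. It has the stated value group and contains $t^{\mu}$ for all $\mu\in\R^r$. A positive element of $E'$ has the form $ct^{\mu}u$, with $c\in M$ positive and $u$ a positive unit of $E'$. Since restricted powers are definable, all its real powers lie in $E'$. By (M1), $E'$ is an elementary substructure of $\mathcal U$, so $E'=E$.
\end{proof}

This already recovers \cite[Theorem 1.1]{JL}. Suppose that $\Rh$ lies between $\Rt$ and $\Rt^{\R}$ and that $k(\Rh)=\Lambda$. By Lemma \ref{val}, the field $K=M\cl{x}$ satisfies the hypothesis of Lemma \ref{powerclosure} with $r\le1$, and $M\hcl{x}\subseteq E$ has the same value group as $K$. So $M\hcl{x}=K$ by Lemma \ref{monomial}(2), and Lemma \ref{reduction} applies.

From now on $\Rt^{\R}$ has power expansions, and $\Rh$ is an arbitrary reduct of $\Rt^{\R}$ with $k(\Rh)=\Lambda$. Let $H$, $\Ht$ and $\Hh$ be the fields of germs at $+\infty$ of unary functions definable in $\Rt^{\R}$, $\Rt$ and $\Rh$. Each is an elementary extension of the corresponding structure, generated by the germ $\xi$ of the identity. We have $v\Ht=v\Hh=\Lambda v(\xi)$.

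\begin{lemma}\label{preserve}
If $f:\R^n\to\R$ is definable in $\Rh$, then $f(\Ht^n)\subseteq\Ht$.
\end{lemma}

\begin{proof}
Give $H$ the order topology, in which $\xi^{-N}\to0$. Let $A\subseteq\Ht\cap\Hh$ be the ring of finite sums $\sum c_i\xi^{\lambda_i}$ with $c_i\in\R$ and $\lambda_i\in\Lambda$.

Given $g$ in $\Ht$ or in $\Hh$, and $N\in\N$, write $g=\sum_{i=1}^mc_i\xi^{r_i}+o(\xi^{-N})$ with $c_i\ne0$ and $r_1>\dots>r_m\ge-N$. The germ $g-\sum_{j<i}c_j\xi^{r_j}$ has value $r_iv(\xi)$, so induction on $i$ gives $r_i\in\Lambda$. Thus $A$ is dense in both $\Ht$ and $\Hh$.

By Lemma \ref{powerclosure} with $M=\R$, the field $H$ is a monomial extension of $\Ht$. By Lemmas \ref{monomial}(3) and \ref{val}(2), no element of $H\setminus\Ht$ is a limit of elements of $\Ht$. Hence $\Ht$ is the topological closure of $A$, and $\Hh\subseteq\Ht$.

We now use induction on $n$, the case $n=0$ being trivial. Let $a\in\Ht^n$, and take a cell $C$ of $\Rh$ on which $f$ is continuous and whose interpretation in $H$ contains $a$. If $C$ is open, then $a$ is a limit of points of $A^n\cap C$. At these points $f$ takes values in $\Hh$, so $f(a)\in\Ht$. Otherwise $f$ agrees on $C$ with a function of $n-1$ of the coordinates that is definable in $\Rh$, and the inductive hypothesis applies.
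\end{proof}

Below, we view a complete $n$-type of $\Rt$ as an ultrafilter of definable subsets of $\R^n$.

\begin{lemma}\label{generic}
Every complete $n$-type $p$ of $\Rt$ has a realization $a$ in some $\mathcal U\succeq\Rt^{\R}$ such that, with $K=\R\cl{a}$:
\begin{enumerate}
\item $f(a)\in K$ for every $f:\R^n\to\R$ definable in $\Rh$;
\item the rank of $a$ for definable closure in $\mathcal U$ equals $\rk(K|\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any realization $a_0$. By Lemma \ref{val}(3), there is a map $t:\R^n\to(0,+\infty)^r$, definable in $\Rt$, such that the values $\gamma_1,\dots,\gamma_r$ of the coordinates of $s=t(a_0)$ form a basis of $v\R\cl{a_0}$. If $r=0$, then $a_0\in\R^n$ and we take $a=a_0$. So assume $r\ge1$.

For $Y\subseteq\R^n$ definable in $\Rt^{\R}$, interpret $Y$ in $H$ and put
\[
W(Y)=\{w\in\Lambda^r: t(b)=(\xi^{-w_1},\dots,\xi^{-w_r})\text{ for some }b\in Y\cap\Ht^n\}.
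\]
Call $Y$ \emph{small} if $W(Y)$ is covered by finitely many proper subspaces of $\Lambda^r$. Definable subsets and finite unions of small sets are small.

We show that no $X\in p$ is small. First, the type of $s$ in $\Rt$ is implied by the conditions
\begin{equation}\label{conditions}
z_1,\dots,z_r>0,\qquad z^{\nu}<1/N\quad(N\ge1,\ \nu\in\Lambda^r,\ \nu\cdot\gamma>0).
\end{equation}
Indeed, by Lemma \ref{monomial}(1), each positive element of $\R\cl{s_1,\dots,s_{j-1}}$ is a unit times a monomial in $s_1,\dots,s_{j-1}$ with exponents in $\Lambda$. The quotient of $s_j$ by that monomial is infinite or infinitesimal, and \eqref{conditions} says which. So \eqref{conditions} and the type of $(s_1,\dots,s_{j-1})$ determine the cut of $s_j$ over this field, and hence the type of $(s_1,\dots,s_j)$.

Since $s\in t(X)$, compactness gives finitely many conditions \eqref{conditions}, with exponents $\nu_1,\dots,\nu_m$ say, that imply $z\in t(X)$. The system of inequalities $\nu_l\cdot w>0$ has the solution $\gamma$ in an ordered $\Lambda$-vector space. By elimination of variables it has a solution in $\Lambda^r$, so it defines a nonempty open subset of $\Lambda^r$. For $w$ in this subset, $(\xi^{-w_1},\dots,\xi^{-w_r})$ lies in $t(X)$, and so $w\in W(X)$ because $\Ht\succeq\Rt$. Thus $X$ is not small.

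By compactness, $p$ has a realization $a$, in some $\mathcal U\succeq\Rt^{\R}$, that lies in no small set. As $a$ realizes $p$, the values $v(t_i(a))$ form a basis of $vK$. They are even $\R$-linearly independent. For if $0\ne\mu\in\R^r$, then each set $Y=\{1/N<t^{\mu}<N\}$ is small, since $\mu\cdot w=0$ on $W(Y)$. So Lemma \ref{powerclosure} applies to $K$, with $M=\R$.

Suppose that (1) fails for $f$. By Lemmas \ref{powerclosure} and \ref{monomial}(3), there is $g$ definable in $\Rt$ such that $h=f-g$ satisfies
\[
v(h(a))=v(t(a)^{\mu})\quad\text{for some }\mu\in\R^r\setminus\Lambda^r.
\]
So $a$ lies in $Y=\{1/N<|h|/t^{\mu}<N\}$ for some $N$. By Lemma \ref{preserve}, $h(\Ht^n)\subseteq\Ht$. Therefore $W(Y)$ is contained in $\{w\in\Lambda^r:\mu\cdot w\in\Lambda\}$, which is a proper subspace. Hence $Y$ is small, a contradiction.

For (2), the $t_i(a)$ are independent for definable closure in $\mathcal U$, by Lemma \ref{val}(3) for $\Rt^{\R}$. Complete them by $b_1,\dots,b_q$ to a basis of $K$ over $\R$ in $\widetilde{\mathcal U}$. The fields $K_j=\R\cl{t(a),b_1,\dots,b_j}$ all have value group $vK$, so $b_{j+1}$ is immediate over $K_j$. By Lemmas \ref{powerclosure} and \ref{monomial}(3), it is not definable over $K_j$ in $\mathcal U$. The basis thus remains independent in $\mathcal U$.
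\end{proof}

\begin{proof}[Proof of Theorem \ref{largest}]
We prove by induction on $n$ that each $f:\R^n\to\R$ definable in $\Rh$ is definable in $\Rt$. Let $n\ge1$. By the inductive hypothesis, the cells of $\Rh$ in $\R^n$ are definable in $\Rt$. By compactness, it is enough to find, in each complete $n$-type $p$ of $\Rt$, a set on which $f$ agrees with a function definable in $\Rt$.

Take $a$ as in Lemma \ref{generic}, and $g$ definable in $\Rt$ with $f(a)=g(a)$. Let $X\in p$ be a cell of least dimension $d$; we may assume $d>0$. Let $\sigma:V\to X$ be the inverse of a coordinate projection of $X$ onto an open cell $V\subseteq\R^d$, and write $a=\sigma(a')$. By Lemma \ref{generic}(2), every subset of $\R^d$ definable in $\Rt^{\R}$ whose interpretation contains $a'$ has nonempty interior.

Let $N$ be given by (M2) for $h=(f-g)\circ\sigma$. Take a $C^N$ cell $C$ of $\Rh$, containing $a$, on which $f$ is $C^N$. Since $C$ is definable in $\Rt$, there is an open cell $V'\subseteq V$ of $\Rt$, containing $a'$, such that $\sigma(V')\subseteq C$ and both $\sigma$ and $g\circ\sigma$ are $C^N$ on $V'$. Then $h$ is $C^N$ on $V'$. Its zero set in $V'$ has nonempty interior, because $h(a')=0$.

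The set of points of $V'$ at which $h$ is $N$-flat is therefore nonempty. It is relatively closed by continuity, and open by (M2). As $V'$ is connected, $h$ vanishes on $V'$. So $f=g$ on the set $\sigma(V')$, which belongs to $p$.
\end{proof}

\end{document}
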